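\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=2cm]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{problem}[equation]{Problem}
\newtheorem{question}[equation]{Question}
\newtheorem{lemmaA}{Lemma}[section]

\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
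\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}
\title[Entropy and Hofer's metric on the sphere]{Topological Entropy and Hofer's Metric on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hamiltonian group of the two-sphere contains Hofer balls of arbitrarily large radius on which the topological entropy is at least a fixed multiple of the radius. Large balls of large entropy were found by Chor--Meiwes \cite{CM} in genus at least two and by Grunder \cite{G} on the torus, and the sphere was the remaining closed surface. The main new estimate is that two equators meeting transversally in $m$ points lie at Hofer distance $O(\log m)$. We combine it with a quasimorphism built from a ramified covering and an averaging argument, devices that also appear, in a different form, in work of Payette \cite{Pa}. The space of equators was recently shown to be unbounded by Polterovich--Shelukhin \cite{PS3}. We show that our estimates have the optimal order.
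\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

A perturbation of small Hofer norm can move points far and can have an arbitrarily large derivative. Nevertheless, Alves and Meiwes \cite{AM} proved that topological entropy on closed surfaces is lower semicontinuous in Hofer's metric. In positive genus, entropy can even survive large perturbations: Khanevsky \cite{K2}, Chor--Meiwes \cite{CM} and Grunder \cite{G} found Hofer balls of arbitrarily large radius consisting of chaotic maps. These results draw on the fundamental group of the surface.

Here we treat the sphere. Write $d$ for Hofer's metric and $\htop$ for topological entropy. The following is a special case of Theorem \ref{thm:main}.

\medskip
\noindent\textsc{Entropy theorem:} There exist $\phi\in\Ham(S^2)$ and constants $c,\kappa>0$ such that, for every integer $p\ge1$ and every $\psi\in\Ham(S^2)$,
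\[ \kappa\,\htop(\psi)\;\ge\;c\,p-d(\phi^p,\psi). \]
\medskip

\noindent Thus the entropy is at least $cp/2\kappa$ on the whole ball of radius $cp/2$ about $\phi^p$. Three further points deserve mention.

\smallskip
(i) The lower bound is linear in the radius, which is the best possible order for balls centred at the powers of one map.

\smallskip
(ii) The maps $\phi^p$ are also far from all products of a given number of maps of bounded entropy. Moreover, the image of a single curve under $\phi^p$ already forces large entropy.

\smallskip
(iii) The proof determines, up to a constant factor, the largest Hofer distance between two equators with at most $m$ transverse intersection points. It is $\log m$.

\smallskip
Part of the method resembles Payette's study of the Poisson bracket invariant \cite{Pa}. He finds rigidity along ``confined'' circles, which are covered by discs but lie in no single one. To handle the sphere, he carries the data through a ramified covering and repairs the symplectic form near the ramification locus, where the data do not feel the change. He then averages. We use similar devices with a different covering, $(S^2)^k\to\CC\PP^k$, to build a Hofer-Lipschitz quasimorphism. The estimate in (iii) turns this quasimorphism into a lower bound for entropy.

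\subsection{Preliminary notions}\label{sec:prelim}

All Hamiltonians and diffeomorphisms are $C^\infty$. For a symplectic manifold $M$, let $\HH(M)$ be the set of compactly supported functions on $[0,1]\times M$, and let $\phi_H^t$ be the flow of $H\in\HH(M)$. Composition of flows makes $\HH(M)$ a group, with product and inverse
\[ (H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1},\qquad \overline H_t=-H_t\circ\phi_H^t . \]
The time-one maps form the group $\Ham(M)$. \emph{Hofer's norm} and \emph{Hofer's metric} are
\[ \|\phi\|=\inf_{\phi_H^1=\phi}\int_0^1(\max H_t-\min H_t)\,dt,\qquad d(\phi,\psi)=\|\phi^{-1}\psi\|. \]

A \emph{quasimorphism} on a group is a real function $q$ for which $|q(gh)-q(g)-q(h)|$ is bounded. The least bound is its \emph{defect}. It is \emph{homogeneous} if $q(g^p)=p\,q(g)$ for all $p\in\Z$. A homogeneous quasimorphism is conjugation invariant and additive on commuting elements. If it vanishes on a normal subgroup, it is constant on the cosets of that subgroup. If $q$ has defect $D$, its \emph{homogenization} $\lim q(g^p)/p$ differs from $q$ by at most $D$ and has defect at most $4D$.

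We use the standard consequences of Smale's theorem \cite{Sm} and Moser's argument. Every symplectomorphism of a sphere is Hamiltonian, and $\pi_1\Ham(S^2)=\Z/2$. Two symplectic embeddings of a closed disc in a sphere differ by a Hamiltonian diffeomorphism. So do two isotopic systems of disjoint circles whose corresponding complementary regions have equal areas.

\subsection{The space of equators}

Give $S^2$ the rotation invariant area form $\omega$ of total area $1$. An \emph{equator} is a smooth embedded circle dividing the sphere into two discs of equal area. The Hofer distance between equators is
\[ d(E,E')=\inf\{\|\phi\| : \phi(E)=E'\}. \]
The group $\Ham(S^2)$ acts on equators transitively and isometrically. The \emph{translation length}
\[ \tau(\psi)=\lim_{p\to\infty}\frac{d(E,\psi^pE)}{p} \]
exists by subadditivity and does not depend on $E$.

\subsection{The entropy problem}

For a symplectic surface $M$ and $\alpha\ge0$, let $\Ent_{\le\alpha}(M)$ be the set of $\psi\in\Ham(M)$ with $\htop(\psi)\le\alpha$.

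\begin{problem}\label{prob}
Let $M$ be a closed symplectic surface and $\alpha\ge0$. Are there Hamiltonian diffeomorphisms of $M$ arbitrarily far from $\Ent_{\le\alpha}(M)$ in Hofer's metric?
\end{problem}

Autonomous Hamiltonian maps of surfaces have zero entropy. Already for $\alpha=0$, the problem therefore strengthens the question of Polterovich and Shelukhin \cite{PS1} about the distance to autonomous maps. The answer is positive in genus at least two \cite{CM} and for the torus \cite[Theorem A]{G}. To our knowledge, the case of the sphere was open for every $\alpha$.

\subsection{Main concepts and results}\label{sec:results}

Complex structures on $S^2$ are taken to be smooth and compatible with the orientation. By uniformization, a complex structure $J$ has a \emph{$J$-chart}, that is, a biholomorphism $(S^2,J)\to\widehat\CC$. It is unique up to M\"obius transformations.

\begin{definition}
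An equator is \textbf{$J$-round} if a $J$-chart maps it to a circle or a line. We write $\EE(J)$ for the set of $J$-round equators.
\end{definition}

\begin{definition}
The \textbf{distance} $\dist(J,J')$ is the logarithm of the maximal dilatation of the identity map $(S^2,J)\to(S^2,J')$.
\end{definition}

The complex structures on an oriented tangent plane form a hyperbolic plane, and $\dist(J,J')$ is the maximum over $x$ of the hyperbolic distance from $J(x)$ to $J'(x)$. Our first result says that round equators depend on the complex structure in a coarsely Lipschitz way. No relation between the complex structure and the area form is assumed.

\begin{theorem}[Conformal inequality]\label{thm:conformal}
There is a universal constant $\kappa_0$ such that, for all $E\in\EE(J)$ and $E'\in\EE(J')$,
\[ d(E,E')\le\kappa_0\,\bigl(1+\dist(J,J')\bigr). \]
\end{theorem}

\begin{theorem}[Intersection inequality]\label{thm:log}
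There is a universal constant $\kappa$ such that any two equators $E,E'$ meeting transversally in $m$ points satisfy
\[ d(E,E')\le\kappa\log m . \]
\end{theorem}

\begin{corollary}\label{cor:tau}
Every $\psi\in\Ham(S^2)$ satisfies $\tau(\psi)\le\kappa\,\htop(\psi)$.
\end{corollary}

\begin{proof}
Let $E$ be a great circle, and let $\ell_p$ be the length of $\psi^pE$ in the round metric of radius one. Yomdin's theorem \cite{Y} states that, for a $C^\infty$ map of a closed manifold, the exponential growth rate of the length of the iterates of a smooth curve is at most the entropy. So $\limsup\frac1p\log\ell_p\le\htop(\psi)$.

By Crofton's formula, a great circle meets $\psi^pE$ in $\ell_p/\pi$ points on average, and almost every great circle is transverse to it. Choose a transverse great circle $E_p$ with at most $\ell_p/\pi$ intersection points. Lemma \ref{lem:two} and Theorem \ref{thm:log} give
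\[ d(E,\psi^pE)\le d(E,E_p)+d(E_p,\psi^pE)\le\tfrac14+\kappa\log(\ell_p/\pi). \]
Divide by $p$ and let $p\to\infty$.
\end{proof}

To use this corollary on a whole Hofer ball, we need a Lipschitz lower bound for $\tau$.

\begin{theorem}\label{thm:qm}
There is a homogeneous quasimorphism $R:\Ham(S^2)\to\R$ such that:
\begin{enumerate}
\item $|R(\psi)-R(\psi')|\le d(\psi,\psi')$ for all $\psi,\psi'$;
\item $R(\psi)=0$ whenever $\psi$ maps some equator to itself;
\item $R(\phi)>0$ for some $\phi$ generated by a Hamiltonian supported in a disc.
\end{enumerate}
\end{theorem}

The main result now follows.

\begin{theorem}[Entropy theorem]\label{thm:main}
Let $R$ and $\phi$ be as in Theorem \ref{thm:qm}, let $c=R(\phi)$, and let $D_R$ be the defect of $R$. Then $|R(\psi)|\le\kappa\,\htop(\psi)$ for every $\psi\in\Ham(S^2)$. Consequently, for all $p,j\ge1$, all $\psi,\psi_1,\dots,\psi_j\in\Ham(S^2)$ and every equator $E$,
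\begin{align*}
\kappa\sum_{i=1}^j\htop(\psi_i)&\ge cp-d(\phi^p,\psi_1\cdots\psi_j)-(j-1)D_R,\\
\kappa\,\htop(\psi)&\ge cp-d(\phi^pE,\psi E)-D_R .
\end{align*}
\end{theorem}

\begin{proof}
If $g\psi^pE=E$, then $R(g\psi^p)=0$, so $p|R(\psi)|\le d(\psi^p,g\psi^p)=\|g\|$. Hence
\begin{equation}\label{eq:lower}
p\,|R(\psi)|\le d(E,\psi^pE).
\end{equation}
It follows that $|R(\psi)|\le\tau(\psi)\le\kappa\,\htop(\psi)$. The first displayed inequality of the theorem then follows from
\[ cp-d(\phi^p,\psi_1\cdots\psi_j)\le R(\psi_1\cdots\psi_j)\le\sum_iR(\psi_i)+(j-1)D_R . \]
For the second, suppose that $g\psi E=\phi^pE$. Then $R(\phi^{-p}g\psi)=0$, so
\[ cp\le R(g\psi)+D_R\le R(\psi)+\|g\|+D_R . \]
Take the infimum over $g$.
\end{proof}

\subsection{The entropy problem on all closed surfaces}

\begin{corollary}
Problem \ref{prob} has a positive answer for every closed symplectic surface and every $\alpha\ge0$. The same conclusion holds for an open disc of finite area.
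\end{corollary}

\begin{proof}
On the sphere, Theorem \ref{thm:main} with $j=1$ gives $d(\phi^p,\Ent_{\le\alpha})\ge cp-\kappa\alpha$. The other closed surfaces are covered by \cite{CM,G}. Finally, $\phi$ belongs to the Hamiltonian group of an open disc in $S^2$. Extension by the identity preserves entropy and does not increase Hofer distances. All open discs of finite area are symplectomorphic up to scale.
\end{proof}

\subsection{Comparison with the literature}

Polterovich and Shelukhin \cite{PS3} recently proved the equator conjecture: the space of equators has infinite Hofer diameter. Theorem \ref{thm:qm} implies that statement, and we claim no priority for Theorem \ref{thm:qm}. We prove it in full because we need the quasimorphism itself. The new results are Theorems \ref{thm:conformal}, \ref{thm:log} and \ref{thm:main}. They bound Hofer distances between equators from above, and this is what links those distances to entropy.

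For diameters of a disc of area one, Khanevsky \cite{K1} proved $d\le m/8+1$ and showed that the linear order is sharp. Theorem \ref{thm:log} shows that the sphere behaves differently. It is the analogue of Hempel's logarithmic bound \cite{He} for the curve complex.

Brandenbursky and Marcinkowski \cite{BM} constructed quasimorphisms on area-preserving groups of surfaces that bound entropy from below. Problem \ref{prob} requires in addition a Lipschitz bound in Hofer's metric. Jia and Webb \cite{JW} constructed quasimorphisms vanishing on the stabilizer of an equator, and left open whether any of them is Hofer-Lipschitz.

\subsection{Sharpness of the estimates}

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item Let $d_m$ be the supremum of $d(E,E')$ over transverse equators with at most $m$ intersection points. There is $c'>0$ such that $c'\log m\le d_m\le\kappa\log m$ for all large $m$.
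\item For $\phi$ as above and fixed $\alpha$, both $\htop(\phi^p)/p$ and $d(\phi^p,\Ent_{\le\alpha})/p$ stay between two positive constants for all large $p$.
\item Entropy is not bounded above by any function of $\tau$.
\end{enumerate}
\end{proposition}

We do not know whether the entropy theorem has the following converse.

\begin{question}
Is $d(\psi,\Ent_{\le0}(S^2))$ bounded by a constant multiple of $1+\htop(\psi)$?
\end{question}

\subsection{Structure of the paper}

Subsections \ref{sec:collars}--\ref{sec:log} prove Theorems \ref{thm:conformal} and \ref{thm:log} by classical function theory. Subsections \ref{sec:gauges}--\ref{sec:qm} are independent of them and prove Theorem \ref{thm:qm}. Their only Floer-theoretic input is Theorem \ref{thm:EP}. Section \ref{sec:sharp} proves Proposition \ref{prop:sharp}. Appendix \ref{app:facts} contains two folklore lemmas, and Appendix \ref{app:survey} records where the techniques come from.

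\section{Proofs of the main results}

\subsection{Round equators and collars}\label{sec:collars}

In a $J$-chart, every family of concentric circles and every family of parallel lines contains an equator, by the intermediate value theorem. Two distinct equators cannot bound nested discs. Two distinct $J$-round equators therefore cross transversally at exactly two points. By Lemma \ref{lem:two}, $\EE(J)$ has diameter at most $1/4$.

A \emph{$J$-collar of width $w$} of an equator $E$ is a holomorphic embedding
\[ \iota:\{e^{-w}<|z|<e^w\}\to(S^2,J) \]
that maps the unit circle onto $E$.

\begin{lemma}\label{lem:collar}
There is a universal $w_0\ge1$ with the following property. If an equator $E$ has a $J$-collar of width $w_0$, then $d(E,E')\le1/2$ for all $E'\in\EE(J)$.
\end{lemma}

\begin{proof}
The collar $\iota$ omits a point on each side of $E$. We can thus choose a $J$-chart $f$ such that $g=f\circ\iota$ omits $0$ and $\infty$, satisfies $g(1)=1$, and has winding number one about $0$ on the unit circle.

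We claim that $g(S^1)$ has positive curvature if the width is large enough. Consider any sequence $g_j$ of such maps with widths tending to infinity. Away from $z=1$ they omit $0,1,\infty$. By Montel's theorem, a subsequence converges locally uniformly on $\CC^*\setminus\{1\}$ in the spherical metric. On a small circle about $1$, the maximum principle gives $\min|g_j|\le1\le\max|g_j|$. So the limit is neither identically $0$ nor identically $\infty$. By Hurwitz's theorem it omits both values, and by the maximum principle the convergence extends across $1$. The limit has winding number one, so it is nonconstant and hence injective. An injective holomorphic map $\CC^*\to\CC^*$ of degree one fixing $1$ is the identity. The subsequence therefore converges to the identity in $C^2$ near $S^1$, which proves the claim.

Now $f(E)$ is a strictly convex curve. Take an equator which is a line in the chart $f$. It must pass through the interior of $f(E)$, since otherwise the two equators would bound nested discs. So it meets $E$ transversally in two points. Lemma \ref{lem:two} and the bound on the diameter of $\EE(J)$ finish the proof.
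\end{proof}

Let $\Delta(x,r)$ be the open disc of centre $x$ and radius $r$ for the spherical metric of curvature one on $\widehat\CC$. The next lemma provides a chart in which no small disc carries more than half of the area.

\begin{lemma}\label{lem:chart}
There is a universal $r_0>0$ such that every $J$ has a $J$-chart $f$ for which all discs $\Delta(x,r_0)$ have $f_*\omega$-area at most $1/2$.
\end{lemma}

\begin{proof}
Start with any $J$-chart. The largest area of a Euclidean disc of radius $r$ in $\CC$ is attained. It depends continuously on $r$ and goes from $0$ to $1$. After an affine change of chart, the unit disc thus has area $1/2$, and every Euclidean disc of radius one has area at most $1/2$. The set $\{|z|>1\}\cup\{\infty\}$ also has area $1/2$. These sets form a fixed open cover of $\widehat\CC$. Choose $r_0$ so that each $\Delta(x,r_0)$ lies in one of them.
\end{proof}

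\subsection{Conformal inequality}

We change the complex structure one small disc at a time, along a partition of unity.

\begin{proof}[Proof of Theorem \ref{thm:conformal}]
\emph{Step 1 -- Reduction to distance one.} For $x\in S^2$, let $t\mapsto J^t(x)$, $t\in[0,1]$, be the hyperbolic geodesic from $J(x)$ to $J'(x)$. It is smooth in $(t,x)$. After subdividing $[0,1]$, it suffices to bound $d(E,E')$ by a universal constant when $\dist(J,J')\le1$. Identify $(S^2,J)$ with $\widehat\CC$ by the chart of Lemma \ref{lem:chart}.

\emph{Step 2 -- Choice of the cover.} Let $\mathcal Q$ be the family of quasiconformal homeomorphisms of $\widehat\CC$ that fix $0,1,\infty$ and have dilatation at most $e$. It is closed under inversion and uniformly equicontinuous \cite[Chapter II, \S5]{LV}. We can therefore choose universal radii $r_1,r_2,r_3\in(0,1)$, in this order, so that for all $g\in\mathcal Q$ and all $x$,
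\[ g^{-1}\Delta(g(x),r_1)\subset\Delta(x,r_0),\qquad \tan\frac{r_2}2<e^{-w_0}\tan\frac{r_1}2,\qquad g\Delta(x,r_3)\subset\Delta(g(x),r_2). \]
Fix a cover of $\widehat\CC$ by discs $\Delta(x_i,r_3)$, $1\le i\le\kappa_0$, and a subordinate partition of unity $\{\rho_i\}$. Set
\[ J_i(x)=J^{\rho_1(x)+\dots+\rho_i(x)}(x). \]
Then $J_0=J$ and $J_{\kappa_0}=J'$. Each $J_i$ is within distance one of $J$, and $J_{i-1}=J_i$ outside $\Delta(x_i,r_3)$.

\emph{Step 3 -- One disc.} Let $g_i$ be the $J_i$-chart fixing $0,1,\infty$. It belongs to $\mathcal Q$. Compose it with a rotation taking $g_i(x_i)$ to $0$, and call the resulting coordinate $z$. The disc $\{|z|<\tan(r_1/2)\}$ lies in $\Delta(x_i,r_0)$, so its area is at most $1/2$. The equator of the form $\{|z|=r\}$ therefore has $r\ge\tan(r_1/2)$. On the other hand, $\Delta(x_i,r_3)$ lies in $\{|z|<\tan(r_2/2)\}$. It is thus disjoint from the annulus $\{re^{-w_0}<|z|<re^{w_0}\}$.

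On this annulus $J_{i-1}=J_i$. So the $J_i$-round equator $\{|z|=r\}$ has a $J_{i-1}$-collar of width $w_0$. By Lemma \ref{lem:collar}, every element of $\EE(J_i)$ is within distance $3/4$ of every element of $\EE(J_{i-1})$. Summing over $i$ gives $d(E,E')\le\kappa_0$.
\end{proof}

\subsection{Intersection inequality}\label{sec:log}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Equators always meet, so $m\ge2$. A regular neighbourhood of $E\cup E'$ is a plumbing of two annuli. That is, $E$ and $E'$ have tubular neighbourhoods, each parametrized by
\[ (x,y)\in(\R/3m\Z)\times(-1,1), \]
which overlap exactly in the $m$ squares $(3j-1,3j+1)\times(-1,1)$, with Euclidean isometries as transition maps. The two metrics $dx^2+dy^2$ agree on the overlap. Choose a Riemannian metric on $S^2$ that equals them on the two cylinders $\{|y|\le1/2\}$, and let $J$ be its complex structure.

Let $a(y)$ be an even smooth function with $1\le a\le2mw_0$, equal to $2mw_0$ for $|y|\le1/4$ and to $1$ near $|y|=1/2$. On the cylinder $\{|y|\le1/2\}$ about $E$, replace the metric by $dx^2+a(y)^2dy^2$. The resulting complex structure $J_1$ satisfies $\dist(J,J_1)\le\log(2mw_0)$. The curve $E$ is now the core of a flat cylinder of circumference $3m$ and half-height at least $mw_0/2$. It thus has a $J_1$-collar of width
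\[ \frac{2\pi}{3m}\cdot\frac{mw_0}{2}>w_0 . \]
Starting again from $J$, stretch the cylinder about $E'$ in the same way to get $J_2$. Lemma \ref{lem:collar} and Theorem \ref{thm:conformal} give
\[ d(E,E')\le1+\kappa_0\bigl(1+\dist(J_1,J_2)\bigr)\le1+\kappa_0\bigl(1+2\log(2mw_0)\bigr). \]
Since $m\ge2$, this is at most a universal multiple of $\log m$.
\end{proof}

\subsection{Operations on quasimorphisms}\label{sec:gauges}

Let $M$ be closed and connected. Let $\NN\subset\HH(M)$ be the normal subgroup of Hamiltonians that have mean zero at each time and generate contractible loops. We call $\zeta:\HH(M)\to\R$ a \emph{gauge} if
\begin{itemize}
\item[(G1)] $\zeta$ is a homogeneous quasimorphism;
\item[(G2)] $G\le G'$ implies $\zeta(G)\le\zeta(G')$, and $\zeta(G+c(t))=\zeta(G)+\int_0^1c(t)\,dt$;
\item[(G3)] $\zeta$ vanishes on $\NN$.
\end{itemize}
A gauge satisfies $\zeta(G)-\zeta(G')\le\int_0^1\max(G_t-G'_t)\,dt$. It depends only on the class of the flow in $\widetilde\Ham(M)$ and on the mean of $G$ over $[0,1]\times M$. Hence $\zeta(G\circ g)=\zeta(G)$ for $g\in\Ham(M)$. A closed set $T$ is \emph{superheavy} if $\zeta(G)=0$ whenever $G$ vanishes on $[0,1]\times T$.

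We will use another form of (G3). For a smooth family $(G^s)_{s\in[0,1]}$ with $G^0=0$, put
\[ A_s=\int_0^1(\partial_sG^s_t)\circ\phi^t_{G^s}\,dt . \]
With $s$ as time, $-A$ generates the path $(\phi^1_{G^s})^{-1}$, and its mean is opposite to that of $G^1$. So every gauge satisfies
\begin{equation}\label{eq:homotopy}
\zeta(G^1)=-\zeta(-A).
\end{equation}
If $G^1\in\NN$, we can take all the $G^s$ in $\NN$, and then $A=0$. So \eqref{eq:homotopy} conversely implies (G3).

Write $\PP^k=\CC\PP^k$, and let $\Omega_k$ be the Fubini--Study form for which lines have area $k+1$. Put $x_i=(k+1)|z_i|^2/|z|^2$. The Clifford torus is $T_k=\{x_0=\dots=x_k=1\}$.

\begin{theorem}[\cite{EP1,BEP,EP2}]\label{thm:EP}
The manifold $(\PP^n,\Omega_n)$ has a gauge of defect at most $2(n+1)$ for which $T_n$ is superheavy.
\end{theorem}

This gauge is the homogenization $\zeta$ of the spectral invariant $c$ of the fundamental class. The function $c$ is subadditive, and $c(G)+c(\overline G)$ is at most the area of a line \cite{EP1,KS}. Hence $c-(n+1)\le\zeta\le c$, which gives the stated defect. Superheaviness is usually stated for autonomous functions. The form above follows by comparing $G$ with $\pm\max_t|G_t|$.

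Fix $n$ from now on. Its value will be chosen in Subsection \ref{sec:qm}. Let $\pi:\PP^{k+1}\dashrightarrow\PP^k$ forget the last coordinate.

\begin{lemma}[Reduction]\label{lem:reduction}
For $1\le k\le n$ there are gauges $\zeta_k$ on $(\PP^k,\Omega_k)$, of defect at most $2(n+1)$, for which $T_k$ is superheavy. They satisfy $\zeta_{k+1}(\widehat G)=\zeta_k(G)$ whenever $\widehat G=G\circ\pi$ on $Y=\{x_{k+1}=1\}$.
\end{lemma}

\begin{proof}
Take $\zeta_n$ from Theorem \ref{thm:EP} and argue by descending induction. We have $\Omega_{k+1}|_Y=\pi^*\Omega_k$. Call $\widehat G$ a lift of $G$ if $\widehat G=G\circ\pi$ on $Y$. The flow of a lift preserves $Y$ and covers the flow of $G$. So the lifts form a subgroup of $\HH(\PP^{k+1})$ that maps homomorphically onto $\HH(\PP^k)$. Elements of the kernel vanish on $Y\supset T_{k+1}$, so $\zeta_{k+1}$ vanishes on the kernel. It therefore descends to a homogeneous quasimorphism $\zeta_k$, with no larger defect.

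Multiplying $G\circ\pi$ by a fixed nonnegative cutoff function gives a linear, order-preserving choice of lifts. Also, $\widehat G+c(t)$ lifts $G+c(t)$. This proves (G2). For a family of lifts, the associated function $A$ is again a lift, so \eqref{eq:homotopy} descends. Finally $T_k=\pi(T_{k+1})$ is superheavy.
\end{proof}

Let $B>0$. A closed $2$-form $\Omega$ on $\PP^k$ is \emph{$B$-tame} if $\Omega(v,iv)>0$ for $v\ne0$ and lines have area $(k+1)B$. These forms make up a convex set containing $B\Omega_k$. Moser's argument along the segment from $B\Omega_k$ to $\Omega$, with Hodge primitives, gives a diffeomorphism $\theta_\Omega$ with $\theta_\Omega^*\Omega=B\Omega_k$. It depends smoothly on $\Omega$. We obtain a gauge on $(\PP^k,\Omega)$,
\[ \zeta_\Omega(G)=B\,\zeta_k\bigl(B^{-1}G\circ\theta_\Omega\bigr), \]
of defect at most $D:=2(n+1)B$.

\begin{lemma}[Deformation]\label{lem:deform}
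Let $(U,\sigma)$ be a connected symplectic manifold. Let $\Omega^s$ be a smooth path of $B$-tame forms and $e_s:U\to\PP^k$ a smooth path of open embeddings with $e_s^*\Omega^s=\sigma$. Suppose that $H_1(U;\R)$ is spanned by loops $\gamma$ for which $e_s\gamma$ bounds a smoothly varying disc of constant $\Omega^s$-area. Then $\zeta_{\Omega^s}((e_s)_*G)$ is independent of $s$ for every $G\in\HH(U)$.
\end{lemma}

\begin{proof}
The maps $\theta_{\Omega^s}^{-1}e_s$ form an isotopy of symplectic embeddings into $(\PP^k,B\Omega_k)$. The periods of the closed $1$-forms generating it are the derivatives of the areas of the discs. So these forms are exact. Cutting off their primitives gives a Hamiltonian isotopy of $\PP^k$ that induces the given isotopy on the support of $G$. Gauges are invariant under Hamiltonian diffeomorphisms.
\end{proof}

The condition on loops is empty when $H_1(U;\R)=0$, for instance when $U=\PP^k$.

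\subsection{Passing through a ramified covering}\label{sec:ramified}

Let $0<C<B$ and $1\le k\le n$. Let $(\Sigma,\omega)$ be a sphere of area
\[ S=2B+(k-1)C . \]
The space $\Conf_k(\Sigma)$ of $k$-element subsets of $\Sigma$ inherits a symplectic form $\omega^{(k)}$ from $\Sigma^k$.

Choose an orientation-preserving diffeomorphism $f:\Sigma\to\PP^1$. Sending $k$ points to the binary form that vanishes at their images gives a ramified covering $\Sigma^k\to\PP^k$. Its branch locus is the zero set of the discriminant, and it identifies $\Conf_k(\Sigma)$ with the complement of that locus. We now repair $\omega^{(k)}$ near the branch locus.

Normalize $dd^c$ by $dd^c\log|z|=\delta_0$. Choose a smooth function $u_1$ on nonzero linear forms with $u_1(\lambda\ell)=u_1(\ell)+S\log|\lambda|$ and $dd^cu_1=f_*\omega$. For a binary form $Q=\ell_1\cdots\ell_k$, set
\[ u(Q)=\sum_{i=1}^ku_1(\ell_i)+\frac{B-C}2\log|\disc Q|,\qquad u_0(Q)=(k+1)B\log|Q| . \]
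The discriminant has degree $2k-2$, and $S+(k-1)(B-C)=(k+1)B$. So $u-u_0$ is a function on $\PP^k$, and it tends to $-\infty$ at the branch locus. We have $dd^cu=\omega^{(k)}$ off that locus, and $dd^cu_0=B\Omega_k$. Let $\widetilde\max$ be a regularized maximum. It is smooth, convex and nondecreasing, commutes with adding a constant to both arguments, and equals $\max$ when the arguments differ by at least one. The \emph{repaired form}
\[ \Omega=dd^c\,\widetilde\max(u,u_0-b) \]
is a $B$-tame K\"ahler form. For large $b$, it equals $\omega^{(k)}$ on any given compact subset of $\Conf_k(\Sigma)$.

For $G\in\HH(\Conf_k(\Sigma))$, define
\[ Z(G)=\zeta_\Omega(G)\qquad(b\text{ large}). \]
This does not depend on the choices. Indeed, $\Conf_k(\Sigma)$ is the complement of an algebraic hypersurface, so it is exhausted by relatively compact open sets $U$ whose inclusions are homotopy equivalences. The spherical braid group has finite abelianization, so $H_1(U;\R)=0$. Any two choices of $(f,u_1)$ are joined by a path \cite{Sm}, and Lemma \ref{lem:deform} applies.

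Thus $Z$ is natural under symplectomorphisms of spheres. It is a monotone homogeneous quasimorphism of defect at most $D$, and it satisfies \eqref{eq:homotopy}. The next lemma compares $k$ points with $k+1$ points.

\begin{lemma}[Adding a point]\label{lem:add}
Let $k<n$, and let $\Sigma^+$ be a sphere of area $2B+kC$. Let a closed disc $\overline P$, with interior $P$, be symplectically embedded in both $\Sigma$ and $\Sigma^+$. Let $\{|w|\le2\}\subset\Sigma^+\setminus\overline P$ be a positively oriented coordinate disc on which the area form is rotation invariant and $\{|w|\le1\}$ has area $B$. Let $\chi(w)$ be supported in $\{|w|<3/2\}$ and equal to $1$ on $\{|w|=1\}$. For $G\in\HH(\Conf_k(P))$, define $G^+\in\HH(\Conf_{k+1}(\Sigma^+))$ by
\[ G^+(\mathbf x\cup\{w\})=G(\mathbf x)\chi(w), \]
extended by zero. Then $Z(G^+)=Z(G)$.
\end{lemma}

\begin{proof}
\emph{Step 1 -- Coordinates.} Choose $f:\Sigma\to\PP^1$ with $f(\overline P)=\{|z|\ge1\}\cup\{\infty\}$. For small $\rho>0$, choose $f_\rho:\Sigma^+\to\PP^1$ equal to $f$ on $\overline P$ and to $\rho w$ on $\{|w|\le2\}$. Represent an unordered $k$-tuple $\mathbf x$ in $P$ by the point $a\in\CC^k$ with
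\[ \prod_{x\in\mathbf x}\bigl(1-z/f(x)\bigr)=1+a_1z+\dots+a_kz^k . \]
These points form a bounded set. Adding the point $w$ multiplies the polynomial by $z-\rho w$. Apply the projective transformation that divides the constant coefficient by $-\rho$ and places it last. Then $\mathbf x\cup\{w\}$ is represented by
\[ \iota_\rho(a,w)=[\,1-\rho wa_1:a_1-\rho wa_2:\dots:a_{k-1}-\rho wa_k:a_k:w\,]. \]
For small $\rho$ this lies in the affine chart $\CC^{k+1}=\{z_0\ne0\}$. As $\rho\to0$, it converges smoothly to the inclusion $\iota_0(a,w)=(a,w)$.

\emph{Step 2 -- A test disc.} If $k\ge2$, fix distinct points $y_1,\dots,y_{k-1}\in P$ and a closed disc $P_0\subset P$ that contains $y_1$ in its interior and misses the others. Define $v:P_0\to\CC^k$ by $v(y)=\{y,y_1,\dots,y_{k-1}\}$. The planar braid group has abelianization $\Z$, and the loop $v|_{\partial P_0}$ spans $H_1(\Conf_k(P);\R)$. Along $v$, the discriminant has one zero, of order two. By Stokes' theorem, a repaired form with $b$ large gives $v$ the area
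\[ A_0=\omega(P_0)+B-C . \]
The same computation on $\Sigma^+$ gives the area $A_0$ to each disc $y\mapsto v(y)\cup\{w\}$. If $k=1$, the first homology vanishes and all mention of $v$ can be ignored.

Choose open sets $U\Subset U_1\Subset\Conf_k(P)$ such that $U$ contains $v(\partial P_0)$ and the support of $G$, and includes as a homotopy equivalence. Put
\[ W=U\times\{|w|<3/2\},\qquad W_1=U_1\times\{|w|<2\}, \]
and let $\sigma$ be the product symplectic form on $W_1$. Let $\Omega^\rho$ be a repaired form for $f_\rho$, with $b$ large, written in the coordinates of Step 1. Then $\iota_\rho^*\Omega^\rho=\sigma$ on $W_1$. The projective group is connected and preserves tameness, so Lemma \ref{lem:deform} gives
\[ Z(G^+)=\zeta_{\Omega^\rho}((\iota_\rho)_*G^+). \]

\emph{Step 3 -- Straightening.} Let $\xi$ be a cutoff function, equal to $1$ on $W$, with compact support $K\subset W_1$. For small $s\ge0$, the map $\Theta_s=\mathrm{id}+\xi\,(\iota_s-\mathrm{id})$ is a diffeomorphism supported in $K$. It equals $\iota_s$ on $W$, and it tends to the identity in $C^1$ as $s\to0$.

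For small $\rho$ we have $\Omega^\rho=(\iota_\rho)_*\sigma$ on $K$. These forms converge uniformly on $K$ to the K\"ahler form $\sigma$. We can thus fix $\rho$ so small that $\Theta_s^*\Omega^\rho$ is $B$-tame for all $0\le s\le\rho$. Put $\Omega'=\Theta_\rho^*\Omega^\rho$. It equals $\sigma$ on $W$, and $Z(G^+)=\zeta_{\Omega'}(G^+)$ by Lemma \ref{lem:deform}.

For $|w|<3/2$, the discs $\Theta_\rho(v\times\{w\})$ and $\iota_\rho(v\times\{w\})$ lie in $\CC^{k+1}$ and have the same boundary. So $\Omega'$ gives $v\times\{w\}$ the area $A_0$.

\emph{Step 4 -- Averaging.} Let $\Omega''$ be the average of $\Omega'$ under the circle action rotating the last coordinate. This action is holomorphic, preserves $(W,\sigma)$ and permutes the discs $v\times\{w\}$. So $\Omega''$ is $B$-tame, equals $\sigma$ on $W$, and gives these discs the area $A_0$. Lemma \ref{lem:deform}, applied to the segment from $\Omega'$ to $\Omega''$, gives $Z(G^+)=\zeta_{\Omega''}(G^+)$.

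\emph{Step 5 -- Reduction.} Let $\Omega$ be any invariant $B$-tame form on $\PP^{k+1}$. A moment map for the action is
\[ \mu([z])=\Omega\text{-area of }\{[z_0:\dots:z_k:\lambda z_{k+1}]:|\lambda|\le1\}. \]
On each fibre of $\pi$ it increases radially from $0$ to $(k+2)B$, with nonzero radial derivative away from the centre. So $Y_\Omega=\mu^{-1}(B)$ is a circle bundle over $\PP^k$, and $\Omega|_{Y_\Omega}=\pi^*\Omega_{\mathrm{red}}$ for a closed form $\Omega_{\mathrm{red}}$. The maximal complex subspaces of $TY_\Omega$ project isomorphically onto $T\PP^k$. Hence $\Omega_{\mathrm{red}}$ tames the complex structure.

Apply the equivariant Moser argument to the segment $\Omega^s$ from $B\Omega_{k+1}$ to $\Omega''$. The resulting isotopy preserves the fixed hyperplane, so it intertwines the moment maps. It therefore maps the hypersurface $Y$ of Lemma \ref{lem:reduction} to $Y_{\Omega^s}$. It descends to an isotopy of $\PP^k$ that pulls $\Omega^s_{\mathrm{red}}$ back to $B\Omega_k$. In particular, the reduced forms are $B$-tame. By Lemmas \ref{lem:reduction} and \ref{lem:deform},
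\[ \zeta_{\Omega''}(\widehat G)=\zeta_{\Omega''_{\mathrm{red}}}(G)\quad\text{whenever }\widehat G=G\circ\pi\text{ on }Y_{\Omega''}. \]
Over $U$, the hypersurface $Y_{\Omega''}$ is $U\times\{|w|=1\}$. So we may take $\widehat G=G^+$, and $\Omega''_{\mathrm{red}}=\omega^{(k)}$ on $U$.

Finally, lift $v$ to $Y_{\Omega''}$ by taking $w$ real and positive. The lift lies in $\CC^{k+1}$ and has the same boundary as $v\times\{1\}$. So $\Omega''_{\mathrm{red}}$ gives $v$ the area $A_0$. Lemma \ref{lem:deform}, applied to the segment from $\Omega''_{\mathrm{red}}$ to a repaired form for $f$, gives $\zeta_{\Omega''_{\mathrm{red}}}(G)=Z(G)$.
\end{proof}

A \emph{link} in $\Sigma$ is a system $L$ of $k$ disjoint circles that cuts $\Sigma$ into two discs of area $B$, called \emph{caps}, and $k-1$ annuli of area $C$. Let $\Lambda_L\subset\Conf_k(\Sigma)$ be the torus of configurations with one point on each circle.

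\begin{lemma}\label{lem:heavy}
If $F\in\HH(\Conf_k(\Sigma))$ and $F_t=c(t)$ on $\Lambda_L$, then $Z(F)=\int_0^1c(t)\,dt$.
\end{lemma}

\begin{proof}
We first show by induction that every neighbourhood of $\Lambda_L$ supports an autonomous $G$ with $0\le G\le1$ and $Z(G)=1$. For $k=1$, the link corresponds to a circle Hamiltonian isotopic to $T_1$, and this follows from Lemma \ref{lem:reduction}.

Given a link with $k+1$ circles in $\Sigma^+$, let $\{|w|=1\}$ be the boundary of a cap. Let $\overline P$ be a disc that contains the other circles and has its boundary in the annulus next to this cap. Lower the area of the complement of $\overline P$ by $C$. This gives a sphere $\Sigma$ in which the other circles form a link. Lemma \ref{lem:add}, with $0\le\chi\le1$ supported near $\{|w|=1\}$, gives the induction step.

Now let $\epsilon>0$, and choose such a $G$ supported where $|F-c(t)|\le\epsilon$. For a large integer $j$ we have $|F-c(t)|\le\epsilon+j(1-G)$ on all of $\PP^k$. For a repaired form $\Omega$ with $b$ large, $\zeta_\Omega(\pm j(1-G))=0$. By (G2), $|Z(F)-\int_0^1c|\le\epsilon$.
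\end{proof}

\subsection{Link quasimorphisms}

\begin{proposition}\label{prop:links}
For $0<C<B$, $1\le k\le n$ and every sphere $\Sigma$ of area $2B+(k-1)C$, there is a function $q_k^{B,C}:\HH(\Sigma)\to\R$ with the following properties.
\begin{itemize}
\item[(Q1)] The function $q_k^{B,C}/k$ is a gauge, and $q_k^{B,C}$ has defect at most $24(n+1)B$. It is natural under symplectomorphisms of spheres, and $q_1^{B,C}$ does not depend on $C$.
\item[(Q2)] If $H_t=c_i(t)$ on the $i$-th circle of a link for each $i$, then $q_k^{B,C}(H)=\sum_i\int_0^1c_i(t)\,dt$.
\item[(Q3)] Let $k<n$, and let a closed disc $\overline P$ of area less than $B+kC$ be symplectically embedded in $\Sigma$ and in $\Sigma^+$. Then $q_{k+1}^{B,C}=q_k^{B,C}$ on $\HH(P)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1 -- Definition.} Fix a link $L$. For $H\in\HH(\Sigma)$, the function $H^{(k)}(\mathbf x)=\sum_{x\in\mathbf x}H(x)$ generates the action of $\phi_H^t$ on configurations. A \emph{truncation} of $H$ is an element $G\in\HH(\Conf_k(\Sigma))$ that agrees with $H^{(k)}$ near the compact set $\{(t,\phi_H^t\mathbf x):t\in[0,1],\ \mathbf x\in\Lambda_L\}$. For two truncations $G,G'$, the Hamiltonian $\overline G\#G'=(G'-G)\circ\phi_G^t$ vanishes on $\Lambda_L$. Lemma \ref{lem:heavy} gives $|Z(G)-Z(G')|\le D$.

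Choose one truncation $G$ for each $H$, and put $z(H)=Z(G)$. Suppose that $G'$ is the chosen truncation of $H'$, and that $G$ equals $H^{(k)}$ on a sufficiently large compact set. Then $G\#G'$ is a truncation of $H\#H'$. So $z$ is a quasimorphism of defect at most $3D$. Let $q$ be its homogenization. Its defect is at most $12D$, and
\[ |q(H)-Z(G)|\le4D\quad\text{for every truncation $G$ of $H$.} \]
Applying Lemma \ref{lem:heavy} to the powers of $H$ gives (Q2) for the link $L$. Functions of time alone are central in $\HH(\Sigma)$, so $q(H+c(t))=q(H)+k\int_0^1c$.

\emph{Step 2 -- Homotopy invariance.} Let $H\in\NN$, and join $0$ to $H$ by a smooth family $H^s$ in $\NN$. Truncate all the $H^s$ by a common cutoff function, obtaining $G^s$. The function $A$ of the family $H^s$ vanishes, so that of the family $G^s$ vanishes on $\Lambda_L$. By \eqref{eq:homotopy} and Lemma \ref{lem:heavy}, $Z(G^1)=0$. Thus $q$ is bounded on the subgroup $\NN$, and so vanishes on it.

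It follows that $q(H\circ g)=q(H)$ for $g\in\Ham(\Sigma)$. Any two links differ by such a $g$, and $Z$ is natural. So $q$ is natural and independent of $L$.

\emph{Step 3 -- Monotonicity.} Let $H\le H'$. Reparametrize time so that both vanish near $t=0,1$. By Step 2, the values of $q$ on their $p$-fold concatenations are $p\,q(H)$ and $p\,q(H')$. The concatenations are ordered, and so are their truncations by a common nonnegative cutoff function. Hence $p\,q(H)\le p\,q(H')+8D$ for all $p$. For $k=1$ the construction does not involve $C$. This completes (Q1).

\emph{Step 4 -- Proof of \emph{(Q3)}.} The choice of embeddings is irrelevant, by naturality. The complement of $\overline P$ in $\Sigma$ has area greater than $B-C$. After enlarging $\overline P$, we may assume that this area is less than $B$. Choose a link $L\subset P$ with one cap containing $\Sigma\setminus P$. The complement of $\overline P$ in $\Sigma^+$ has area greater than $B$, so it contains a coordinate disc as in Lemma \ref{lem:add}. Then $L\cup\{|w|=1\}$ is a link in $\Sigma^+$.

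Let $H\in\HH(P)$, and let $G$ be a truncation of $H$ supported in $\Conf_k(P)$. If $\chi=1$ near $\{|w|=1\}$, then $G^+$ is a truncation of $H$ on $\Sigma^+$. By Lemma \ref{lem:add}, $q_{k+1}^{B,C}-q_k^{B,C}$ is bounded on $\HH(P)$. Being homogeneous, it vanishes there.
\end{proof}

\subsection{A quasimorphism vanishing on the stabilizer}\label{sec:qm}

\begin{proof}[Proof of Theorem \ref{thm:qm}]
Use coordinates $s=\pi|z|^2$ and $\theta\in\R/\Z$ on the plane, so that the area form is $ds\wedge d\theta$. Put $\DD(a)=\{s<a\}$. Let $N$ be a large integer, to be fixed in Step 2, and take $n=4N$.

\emph{Step 1 -- Quasimorphisms on a disc.} For integers $B\ge3$ and $C\in\{1,2\}$, embed $\DD(2N+1)$ in a sphere of area $2B+(n-1)C$. Let $\nu_{B,C}$ be the restriction of $q_n^{B,C}$ to $\HH(\DD(2N+1))$. Repeated use of (Q3) gives
\begin{equation}\label{eq:stable}
\nu_{B,C}(H)=q_k^{B,C}(H)\quad\text{if $1\le k\le n$ and $H$ is supported in }\DD(B+kC).
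\end{equation}

For $H$ supported in the annulus $\{N<s<2N\}$, write $\widetilde H(s,\theta)=H(s-1,\theta)$. We claim that
\begin{equation}\label{eq:shift}
\nu_{B,1}(\widetilde H)=\nu_{B,1}(H)\qquad(3\le B\le N).
\end{equation}
Indeed, compute $\nu_{B,1}(H)$ by \eqref{eq:stable} with $k=n-1$. In that sphere, the complement of $\DD(N)$ is a disc of area $2B+k-1-N<B+k$ that contains the support of $H$. By (Q3), we may increase the area of $\DD(N)$ by one and pass to $q_n^{B,1}$. This turns $H$ into $\widetilde H$.

\emph{Step 2 -- Circles covered by two discs.} Fix a smooth function $\eta:\R\to[0,1]$, supported in $(1,2)$ and equal to $1$ on $[5/4,7/4]$. Fix a smooth function $\beta:\R/\Z\to[0,1]$, equal to $0$ near $0$ and to $1$ on $[1/4,3/4]$. Put $\epsilon=1/(8\max|\eta'|)$ and
\[ f=\epsilon N\eta(s/N),\qquad f_1=\beta(\theta)f,\qquad f_2=(1-\beta(\theta))f,\qquad F=f\sin^2(\pi s/2). \]
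Let $\psi_t$ be the flow of $-f_1$, and set
\[ H=(-f_1)\#F=(F-f_1)\circ\psi_t^{-1}. \]
Since $0\le F\le f_1+f_2$, we have
\[ -f_1\le H\le f_2\circ\psi_t^{-1}. \]
Along $\psi_t$ we have $|\dot\theta|=|\partial_sf_1|\le1/8$. So the upper bound is supported in $\{|\theta|\le3/8\}$, while the lower bound vanishes near $\{\theta=0\}$. Each bound is thus supported in a disc of area less than $N$. Such a disc lies in a cap of a link with parameters $(B,C)=(N,2)$. The same holds after the shift. By (Q2) and monotonicity,
\[ \nu_{N,2}(H)=\nu_{N,2}(\widetilde H)=0 . \]

Now consider $\nu_{3,2}$, whose defect is at most $72(n+1)$. The function $f_1$ is supported in a disc, so it is conjugate to $\widetilde f_1$. Hence $\nu_{3,2}(-f_1)=\nu_{3,2}(-\widetilde f_1)$. The circles $s=3,5,7,\dots$ form a link. We have $F=f$ at odd values of $s$ and $F=0$ at even ones. So (Q2) gives $\nu_{3,2}(F)\ge\epsilon N(N/4-1)$ and $\nu_{3,2}(\widetilde F)=0$. Therefore
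\[ \nu_{3,2}(H)-\nu_{3,2}(\widetilde H)\ge\epsilon N(N/4-1)-144(4N+1). \]
As $\epsilon$ does not depend on $N$, we can fix $N$ so that the right-hand side is positive.

\emph{Step 3 -- A nonzero combination.} Put
\[ r_B=\nu_{B,1}-\nu_{B,2}-\nu_{B+1,2},\qquad \delta_B=\nu_{B,2}(H)-\nu_{B,2}(\widetilde H). \]
By \eqref{eq:shift}, $r_B(\widetilde H)-r_B(H)=\delta_B+\delta_{B+1}$ for $3\le B<N$. Since $\delta_3\ne0$ and $\delta_N=0$, one of these sums is nonzero. Fix the corresponding $B$. Then $r_B$ does not vanish identically on $\HH(\DD(2N+1))$.

However, $r_B$ vanishes on $\HH(\DD(B+1))$. There, $\nu_{B,1}=q_1^{B,1}=q_1^{B,2}=\nu_{B,2}$ by \eqref{eq:stable}, and $\nu_{B+1,2}=0$ by (Q2). So there is an integer $l\ge1$, with $B+l\le2N$, such that $r_B$ vanishes on $\HH(\DD(B+l))$ but not on $\HH(\DD(B+l+1))$.

\emph{Step 4 -- Back to the sphere.} Let $\Sigma$ have area $2B+2l$. Since $2l+1\le n$, the three terms of
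\[ R=q_{2l+1}^{B,1}-q_{l+1}^{B,2}-q_l^{B+1,2} \]
are all defined on $\HH(\Sigma)$. By \eqref{eq:stable}, $R=r_B$ on $\HH(\DD(B+l+1))$. So $R$ is nonzero on some Hamiltonian supported in a disc. It vanishes on every Hamiltonian supported in an open disc of half the total area.

We have $2l+1=(l+1)+l$. So $R$ is unchanged by adding functions of time, and
\[ |R(K)-R(K')|\le(2l+1)\int_0^1\bigl(\max(K_t-K'_t)-\min(K_t-K'_t)\bigr)\,dt . \]
By (G3) and the finiteness of $\pi_1\Ham(\Sigma)$, the function $R$ descends to a Hofer-Lipschitz homogeneous quasimorphism on $\Ham(\Sigma)$.

Suppose that $\psi$ preserves an equator $E$. By Lemma \ref{lem:stab}, $\psi^2$ is generated by a Hamiltonian $K$ that vanishes on $E$. This $K$ is a uniform limit of sums $K_++K_-$, with $K_\pm$ supported in the two open discs bounded by $E$. The two summands commute, so $R(K_++K_-)=R(K_+)+R(K_-)=0$. Hence $R(\psi)=0$.

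It remains to rescale $\Sigma$ to area one, to divide $R$ by its Lipschitz constant, and to replace the map on which $R$ is nonzero by its inverse if necessary.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

We prove the three parts of Proposition \ref{prop:sharp} in order.

\subsection{The intersection inequality}

The upper bound in (1) is Theorem \ref{thm:log}. For the lower bound, let $\lambda\ge2$ be a Lipschitz constant of $\phi$ in the round metric, and let $E$ be a great circle. The curve $\phi^pE$ has length at most $2\pi\lambda^p$. By Crofton's formula, some great circle $E_p$ meets it transversally in at most $2\lambda^p$ points. By \eqref{eq:lower} and Lemma \ref{lem:two},
\[ d(E_p,\phi^pE)\ge cp-\tfrac14 . \]
Taking $p=\lfloor\log(m/2)/\log\lambda\rfloor$ proves (1). \qed

\subsection{The entropy theorem}

We have $\htop(\phi^p)=p\,\htop(\phi)$ and $c/\kappa\le\htop(\phi)<\infty$. The identity has zero entropy, so
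\[ cp-\kappa\alpha\le d(\phi^p,\Ent_{\le\alpha})\le p\,\|\phi\| . \]
This proves (2). For (3), rescale $\phi$ so that it is supported in a hemisphere. Its powers then preserve an equator, so they have $\tau=0$, while their entropies tend to infinity. \qed

\appendix

\section{Two facts about equators}\label{app:facts}

Both statements are folklore, and we include proofs for completeness.

\begin{lemmaA}\label{lem:two}
If two equators meet transversally in exactly two points, their distance is at most $1/4$.
\end{lemmaA}

\begin{proof}
The four complementary regions have areas $a,\frac12-a,a,\frac12-a$ in cyclic order. Choose an orientation-preserving diffeomorphism $g$ taking the two equators to two great circles whose lunes have the corresponding areas. Write $g^*\omega-\omega=d\lambda$. By Stokes' theorem, $\lambda$ has zero periods on the union of the two equators. Its restriction is therefore the differential of a function that is smooth on each circle. The crossings are transverse, so this function extends smoothly to $S^2$. Subtracting its differential, we may assume that $\lambda$ pulls back to zero on both circles.

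The Moser vector field is then tangent to both circles, so $g$ can be made area-preserving. One great circle is carried to the other by a rotation through an angle of at most $\pi/2$. Such a rotation has Hofer norm at most $1/4$.
\end{proof}

\begin{lemmaA}\label{lem:stab}
If $\psi\in\Ham(S^2)$ preserves each of the two discs bounded by an equator $E$, then $\psi$ is generated by a Hamiltonian vanishing on $E$.
\end{lemmaA}

\begin{proof}
By Smale's theorem for the disc \cite{Sm}, $\psi$ is joined to the identity by diffeomorphisms $g_t$ preserving both discs. The forms $g_t^*\omega-\omega$ integrate to zero over each disc. They thus have primitives that pull back to zero on $E$, and these can be chosen to depend linearly on the form. Moser's argument corrects $g_t$ to a symplectic isotopy with the same endpoints that preserves $E$. Its Hamiltonian is constant on $E$ at each time, and we subtract this constant.
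\end{proof}

\section{Short survey of the methods}\label{app:survey}

Entov and Polterovich \cite{EP1} constructed the first Hofer-Lipschitz quasimorphism on $\Ham(S^2)$. Khanevsky \cite{K1} observed that such a quasimorphism bounds distances between curves from below if it vanishes on the stabilizer of a curve. This is inequality \eqref{eq:lower}.

Following Mak and Smith \cite{MS}, invariants of links in symmetric products were introduced by Polterovich--Shelukhin \cite{PS2} and by Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{C1}. Properties (Q1) and (Q2) are modelled on those of the link quasimorphisms of \cite{C1}, and the usefulness of their small defects was shown in \cite{C2}. Smoothing the symplectic form near the diagonal goes back to Perutz \cite{Pe}. Lemma \ref{lem:reduction} is an instance of Borman's reduction of quasimorphisms \cite{Bo}. Our functions $q_k^{B,C}$ are defined through reduction, and we neither need nor prove that they agree with those of \cite{C1}.

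For $l=1$, the combination defining $R$ was considered by Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{BFPS}. They showed that it vanishes on autonomous maps and asked whether it vanishes identically. Serraille and Trifa \cite{ST} proved that it vanishes on the stabilizer of an equator, using a K\"unneth formula of which (Q3) is a counterpart. Our argument does not identify the value of $l$. The equator conjecture itself was settled in \cite{PS3}.

The proofs of Theorems \ref{thm:conformal} and \ref{thm:log} borrow two ideas from the theory of the curve complex. The assignment $J\mapsto\EE(J)$ plays the role of the coarsely Lipschitz map from Teichm\"uller space to the curve complex used by Masur and Minsky \cite{MM}. The flat structure attached to a pair of curves is Thurston's, and Bowditch \cite{Bw} used its stretchings to connect the two curves. In our setting, the bisecting round circles take the place of the shortest essential curves.

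\end{document}
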